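# Gauss curvature flow becomes round at the scale of the initial inradius

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a convergence theorem for the flow of convex bodies in $\mathbb R^{n+1}$ with speed $K^\alpha$, $\alpha>1/2$, in which no constant depends on the initial body. The solution becomes smooth and round, at the optimal rate, as soon as it reaches the scale of the initial inradius. At every time it is comparable to the intersection of the initial body with a ball. The range $\alpha>1/2$ is sharp. As a consequence, every compact convex ancient solution is a shrinking ball or sweeps out a cylinder $\mathbb R^k\times\mathcal D$ with bounded cross-section, and every such cylinder occurs.

## 1. Introduction

Let $n\ge1$. Convex bodies $\Omega_t\subset\mathbb R^{n+1}$ move by the $\alpha$-Gauss curvature flow if their support functions $u(\cdot,t):S^n\to\mathbb R$ satisfy
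$$\partial_tu=-K^\alpha,\qquad K^{-1}=\det(\nabla^2u+uI).$$
A smooth uniformly convex body shrinks to a point at a finite time $T$ [T, C1]. An arbitrary convex body has a unique viscosity solution, which is the limit of smooth solutions and also shrinks to a point [A3, Theorem 15].

We place the extinction point at the origin, and write $B_\rho$ for the ball of radius $\rho$ about it. Put
$$r_0=\text{inradius of }\Omega_0,\qquad d(t)=\operatorname{diam}\Omega_t,\qquad R(t)=\big((n\alpha+1)(T-t)\big)^{1/(n\alpha+1)}.$$
Thus $B_{R(t)}$ is the shrinking ball with extinction time $T$. For $\alpha=1$ it has the same volume as $\Omega_t$.

### Previous results

The problem goes back to Firey [F]. Andrews [A2] proved convergence to a round point for $n=2$, $\alpha=1$. For $\alpha=1$ and all $n$, Guan and Ni [GN] proved that $u/R$ satisfies $C^0$ and $C^\ell$ bounds depending on the smooth initial body, and converges to a soliton. Andrews, Guan and Ni [AGN] extended this to $\alpha>1/(n+2)$. Brendle, Choi and Daskalopoulos [BCD] showed that the soliton is round; for curves see [A4]. Round-point convergence was recently proved for the speeds $\sigma_k$ as well [LWZZ].

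In all these theorems the constants depend on the initial body, and the entropy bounds degenerate for thin bodies. They do not identify the time at which the solution becomes round.

Accordingly, little is known about compact ancient solutions whose eccentricity is unbounded. For $n=1$, those that sweep out the plane are circles, by [DHS, W] for $\alpha=1$ and by [Ch] for $\alpha>1/2$. For $n\ge2$ there are rigidity theorems under pinching assumptions [RS]. For $\alpha=1$, there is existence and uniqueness in cylinders $\mathbb R\times\mathcal D$ with $\mathcal D$ bounded and $C^{1,1}$ [CCD]. Rotationally symmetric examples in $\mathbb R^3$ are constructed in [CCN], in a slab for $\alpha=1$ and in a round cylinder for $\alpha>1/2$.

### New results

**Theorem A (universal convergence).** *Let $\alpha>1/2$. There are constants $\theta=\theta(n,\alpha)>0$ and $C_\ell=C(n,\alpha,\ell)$ with the following property. For every convex body $\Omega_0$ and every $t$ with $R(t)\le\theta r_0$, the body $\Omega_t$ is smooth and uniformly convex, and*
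$$\Big\|\frac{u(\cdot,t)}{R(t)}-1\Big\|_{C^\ell(S^n)}\le C_\ell\Big(\frac{R(t)}{r_0}\Big)^{(n+2)\alpha-1}\qquad\text{for all }\ell\ge0 .$$

No bound on the diameter, entropy or curvature of $\Omega_0$ enters. In the setting of [GN], where $\alpha=1$, $|\Omega_0|=|B_1|$ and $\tau=-\log R$ is the normalized time, the theorem reads
$$\|u/R-1\|_{C^\ell}\le C(n,\ell)\,(r_0e^{\tau})^{-(n+1)}\qquad\text{for }\tau\ge\log(1/r_0)+C(n).$$

The threshold is sharp, up to the value of $\theta$, for *every* initial body. Indeed, $\Omega_t\subset\Omega_0$, so $|u/R-1|\le1/2$ forces $R\le2r_0$. In Section 8 we show that the exponent is optimal and that the theorem fails for every $0<\alpha\le1/2$.

Theorem A follows from a description of the whole evolution.

**Theorem B (shape at all times).** *Let $\alpha>1/2$. There are $c,C,\gamma>0$, depending only on $n$ and $\alpha$, such that the following hold for every convex body $\Omega_0$ and all $t\in[0,T)$.*

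*(a) $c\,(\Omega_t-\Omega_t)\subset\Omega_t$.*

*(b) $\big(1-C(\rho/d(t))^\gamma\big)(\Omega_0\cap B_\rho)\subset\Omega_t$ for every $\rho>0$ for which the factor is positive. In particular,*
$$c\,(\Omega_0\cap B_{d(t)})\subset\Omega_t\subset\Omega_0\cap B_{d(t)}.$$

*(c) $c\,|\Omega_t|^\alpha d(t)^{1-\alpha}\le T-t\le C\,|\Omega_t|^\alpha d(t)^{1-\alpha}$.*

Part (a) says that the extinction point lies uniformly deep in the body, however thin the body is. It is a universal form of the lower bound for $u$ in [GN].

**Theorem C (ancient solutions).** *Let $\alpha>1/2$, and let $(\Omega_t)_{t<0}$ be a compact convex viscosity solution that shrinks to the origin at time $0$. Put $\mathcal O=\bigcup_t\operatorname{int}\Omega_t$. Then either $\Omega_t=B_{R(t)}$ for all $t$, or, after a rotation,*
$$\mathcal O=\mathbb R^k\times\mathcal D,\qquad 1\le k\le n,\quad \mathcal D\subset\mathbb R^{n+1-k}\text{ bounded, open and convex}.$$
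*Conversely, up to translation, every such set arises from a compact ancient solution.*

To our knowledge, Theorems A and B are new, and Theorem C is new for every $n\ge2$, even for $\alpha=1$. We do not claim that $\mathcal O$ determines the ancient solution. The constants come from compactness arguments and are not explicit.

**Method.** We induct on the principal axes of the body. Suppose the extinction point is well centred along the first $k-1$ axes. A volume estimate, summed over dyadic times in the spirit of [W], shows that the $k$-th axis survives until the longer ones have shrunk to its size. Alexandrov reflection, applied to a collapsed limit, then gives centring along the $k$-th axis.

## 2. Preliminaries

Except in Proposition 7(ii), we assume $\alpha>1/2$. Put
$$N=n+1,\qquad \beta=\frac1{n\alpha+1},\qquad p=1-\frac1\alpha\in(-1,1),\qquad F=K^\alpha .$$
Constants $c,C$ depend only on $n,\alpha$ unless indicated, and $X\approx Y$ means $cY\le X\le CY$. For standard convex geometry we refer to [S].

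If $\Omega_t$ is a solution, so is each dilate $q+\Lambda(\Omega_{t\Lambda^{-1/\beta}}-q)$. Comparison with dilates about an interior point shows that solutions, extinction times and extinction points depend continuously on $\Omega_0$ in the Hausdorff metric. It therefore suffices to prove Theorems A and B for smooth uniformly convex solutions shrinking to the origin. We call these *flows*. Any statement about flows may be applied after restarting at a later time.

### Convex bodies

Let $D\Omega=\Omega-\Omega$. Its support function is the width $w=w_\Omega$. A point $q$ is **$\delta$-deep** in $\Omega$ if $q+\delta D\Omega\subset\Omega$. This notion is affinely invariant.

The centroid is $\frac1{N+1}$-deep. Hence the surface area measure, which is $dS_\Omega=F^{p-1}dx$ in the smooth case, satisfies
$$\int_{S^n} w\,dS_\Omega\le N(N+1)|\Omega|. \tag{1}$$

If $d$ is the diameter and $\xi$ its direction, then $d|x\cdot\xi|\le w(x)\le d$. Since $p>-1$, this gives
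$$\int_{S^n}w^p\approx d^p,\qquad\langle w\rangle_p\approx d,\qquad\int_{\{w\le\varepsilon d\}}w^p\le C\varepsilon^{1+p}d^p. \tag{2}$$
Here $\langle\cdot\rangle_p$ is the power mean over $S^n$ (the geometric mean if $p=0$).

For $1\le k\le N$, let $a_k(\Omega)$ be the largest radius of a $k$-dimensional disc in $D\Omega$ centred at $0$. Put $a_{N+1}=0$ and $a_k(t)=a_k(\Omega_t)$. These quantities are continuous and monotone under inclusion, and $a_1=d$. If the John ellipsoid of $D\Omega$ has semi-axes $b_1\ge\dots\ge b_N$, then $b_k\le a_k\le\sqrt N\,b_k$.

### The Harnack inequality

For every $\alpha>0$ and fixed normal $x$, the function $t^{1-\beta}F(x,t)$ is nondecreasing [C2, A1]. Equivalently, $u$ is concave in $t^\beta$. Since $u\to0$ as $t\to T$, we get $u(t)\ge(1-(t/T)^\beta)u(0)$, and so
$$\Omega_t\supset\beta(1-t/T)\,\Omega_0. \tag{3}$$
Integrating $F$ over $[t,T]$ and over $[0,t]$ gives
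$$F(t)\le\frac{2u(t)}{T-t}\quad(t\ge T/2),\qquad\quad F(t)\ge\beta\,\frac{u(0)-u(t)}{t}\quad(t>0). \tag{4}$$

### Entropy

Following [F, GN, AGN], let $J=\log\langle u\rangle_p-\frac1N\log|\Omega_t|$, where $u$ is taken with respect to any fixed interior point. Put $f=F/u$, and let $\mathbb E$ denote the average with weight $u^p\,dx$. Then
$$\frac{dJ}{dt}=-\mathbb Ef+\frac{\mathbb E f^{p}}{\mathbb Ef^{p-1}}\le0. \tag{5}$$
This is Chebyshev's inequality for the oppositely ordered functions $f$ and $f^{p-1}$. Equality holds only if $K^\alpha/u$ is constant. Since $\alpha>1/(n+2)$, a smooth uniformly convex body with this property is a ball centred at the base point [BCD, A4].

## 3. Estimates independent of the shape

The map sending $(x,t)$ to the point of $\partial\Omega_t$ with normal $x$ parametrizes $\Omega_0\setminus\{0\}$, with Jacobian $F/K=F^p$. So the volume swept out with normals in $E\subset S^n$ is
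$$\mathcal V(E)=\int_0^T\!\!\int_EF^p\,dx\,dt.$$
Write $w_t=w_{\Omega_t}$, $\alpha'=\min(\alpha,1)$ and $\gamma=(1+p)\alpha'/N$.

**Lemma 1.** *Every flow satisfies*
$$|\Omega_0|\approx T^{1-p}d(0)^p, \tag{6}$$
$$\mathcal V(\{w_0\le\varepsilon d(0)\})\le C\varepsilon^{N\gamma}|\Omega_0|\quad(\varepsilon>0), \tag{7}$$
$$d(t)\le C(1-t/T)^\beta d(0). \tag{8}$$

*Proof.* We first claim that
$$\mathcal V(E)\le C|\Omega_0|^{1-\alpha'}\Big(T^{1-p}\int_Ew_0^p\Big)^{\alpha'}. \tag{9}$$
If $\alpha\ge1$, then $0\le p<1$, and Jensen's inequality gives $\int_0^TF^p\,dt\le T^{1-p}u(0)^p\le T^{1-p}w_0^p$.

If $\alpha<1$, then Hölder's inequality, (1) and (3) give
$$\int_EF^p\le\Big(\int w_tF^{p-1}\Big)^{1-\alpha}\Big(\int_Ew_t^p\Big)^\alpha\le C|\Omega_0|^{1-\alpha}(1-t/T)^{\alpha-1}\Big(\int_Ew_0^p\Big)^\alpha .$$
Integrating in $t$ proves (9).

Taking $E=S^n$ in (9) gives the upper bound in (6). At $t=T/2$ we have $F\le4w_t/T$ by (4). So (1), (2) and (3) give
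$$|\Omega_0|\ge c\int w_tF^{p-1}\ge cT^{1-p}\int w_t^p\ge cT^{1-p}d(0)^p.$$
This proves (6). Now (7) follows from (9), (2) and (6).

For (8), apply (5) on $[0,t]$ with base point the centroid of $\Omega_t$. For this base point, $\langle u(t)\rangle_p\ge c\,d(t)$ and $\langle u(0)\rangle_p\le d(0)$. Using (6) at times $0$ and $t$, we obtain
$$\Big(\frac{d(t)}{d(0)}\Big)^N\le C\frac{|\Omega_t|}{|\Omega_0|}\le C(1-t/T)^{1-p}\Big(\frac{d(t)}{d(0)}\Big)^p.$$
Since $(1-p)/(N-p)=\beta$, this is (8). ∎

From now on we write $t_i=(1-2^{-i})T$.

**Lemma 2 (persistence).** *For each $\delta>0$ there is $C_\delta$ with the following property. Suppose every $\Omega_s$ has a $\delta$-deep point $q_s\in B_\rho$, and let $Y=\Omega_0\cap B_\rho$. If $C_\delta(\rho/d(t))^\gamma\le\varepsilon\le1$, then*
$$(1-\varepsilon)Y+\varepsilon\bar q\subset\Omega_t$$
*for some $\bar q$ in the convex hull of the points $q_s$.*

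*Proof.* We first treat one dyadic step. Let $\Omega'=\Omega_{t_1}$ and $q'=q_{t_1}$. Fix $y\in Y$, and put
$$Z=\operatorname{conv}(\{y\}\cup\Omega')\setminus\Omega'.$$
A point $z\in Z$ lies on $\partial\Omega_s$ for some $s<t_1$, say with normal $x$. Then $z\cdot x>u(x,t_1)$, and hence $y\cdot x>u(x,t_1)$. By deepness and (3),
$$\rho>u(x,t_1)\ge q'\cdot x+\delta w_{t_1}(x)\ge-\rho+\tfrac12\beta\delta\,w_0(x).$$
So (7) gives $|Z|\le C(\delta)(\rho/d(0))^{N\gamma}|\Omega_0|$.

Let $0<\eta\le1$ and $y_\eta=(1-\eta)y+\eta q'$. The body $y_\eta+\eta\delta D\Omega'$ is symmetric about $y_\eta$ and lies in $\operatorname{conv}(\{y\}\cup\Omega')$. If $y_\eta\notin\Omega'$, at least half of this body lies in $Z$, so $|Z|\ge c(\delta)\eta^N|\Omega_0|$. Consequently $y_\eta\in\Omega'$ whenever $C'(\delta)(\rho/d(0))^\gamma\le\eta\le1$.

Now choose $j$ with $t_{j-1}\le t<t_j$, and put $\eta_i=C'(\delta)(\rho/d(t_i))^\gamma$. For $i<j$, (8) gives $d(t)\le C2^{-\beta(j-i)}d(t_i)$. Thus $\sum_{i<j}\eta_i\le\varepsilon$ if $C_\delta$ is large enough. Restarting at $t_i$ gives
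$$(1-\eta_i)(\Omega_{t_i}\cap B_\rho)+\eta_iq_{t_{i+1}}\subset\Omega_{t_{i+1}}\cap B_\rho .$$
Composing these inclusions yields $(1-\varepsilon')Y+\varepsilon'\bar q\subset\Omega_{t_j}\subset\Omega_t$ for some $\varepsilon'\le\varepsilon$. Since $Y$ is convex and contains $\bar q$, we may replace $\varepsilon'$ by $\varepsilon$. ∎

The next lemma is a stable form of Alexandrov reflection; compare [CG].

**Lemma 3.** *Let $|e|=1$, $\lambda>0$ and $0<\varepsilon\le1$. Let $\mathcal R$ be the reflection in $\{y\cdot e=\lambda\}$, and let $H=\{y\cdot e\le\lambda\}$. If a flow satisfies $\mathcal R(\Omega_0\cap H)\subset\Omega_0+\varepsilon D\Omega_0$, then $\lambda\le C\varepsilon^\beta d(0)$.*

*Proof.* Let $q$ be the centroid of $\Omega_0$, let $\Lambda=1+(N+2)\varepsilon$, and put $\widetilde\Omega_t=q+\Lambda(\Omega_{t\Lambda^{-1/\beta}}-q)$. Then $\Omega_0+\varepsilon D\Omega_0\subset\operatorname{int}\widetilde\Omega_0$. By comparison, $\Omega_t\subset\operatorname{int}\widetilde\Omega_t$ for $t<T$.

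We claim that $\mathcal R(\Omega_t\cap H)\subset\operatorname{int}\widetilde\Omega_t$ for $t<T$. A first contact point cannot lie on $\partial H$, because it would then belong to $\Omega_t$. A first contact off $\partial H$ contradicts the strong maximum principle for the smooth solutions $\mathcal R\Omega_t$ and $\widetilde\Omega_t$.

Thus $2\lambda e=\mathcal R0\in\widetilde\Omega_T$. By (8),
$$2\lambda\le(\Lambda-1)|q|+\Lambda\,d(T\Lambda^{-1/\beta})\le C\varepsilon^\beta d(0).\qquad∎$$

## 4. A strict convexity lemma

We need Caffarelli's localization argument [Ca] with a weight that may vanish at the boundary. Related results for doubling densities appear in [JS]. We include the proof.

**Lemma 4.** *Let $Q\subset\mathbb R^\nu$ be a convex body. Let $G>0$ on $\operatorname{int}Q$, with $G^{1/m}$ concave for some $m\ge1$. Let $\psi:\mathbb R^\nu\to\mathbb R$ be convex, with $\operatorname{int}Q\subset\partial\psi(\mathbb R^\nu)\subset Q$. Suppose that on each ball the measure $E\mapsto\int_{\partial\psi(E)}G$ lies between two positive multiples of Lebesgue measure. Then $\psi$ is strictly convex.*

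*Proof.* Suppose not. After subtracting an affine function, $\psi\ge0$ and $\Sigma=\{\psi=0\}$ has more than one point. Since $Q$ has interior, $\Sigma$ contains no line, so it has an exposed point. Choose coordinates $\eta$ such that
$$\Sigma\subset\{\eta_1\le0\},\qquad\Sigma\cap\{\eta_1=0\}=\{0\}.$$
Choose $\bar\eta\in\Sigma$ with $\bar\eta_1=-b<0$.

Let $\psi_\varepsilon=\psi-\varepsilon(\eta_1+b)$. As $\varepsilon\downarrow0$, the closed convex sets $S_\varepsilon=\{\psi_\varepsilon\le0\}$ decrease to the compact set $\Sigma\cap\{\eta_1\ge-b\}$. So they eventually lie in a fixed ball, and $0<\delta_\varepsilon:=\max_{S_\varepsilon}\eta_1\to0$.

Make an affine change of variables taking $S_\varepsilon$ to a set $\tilde S$ with $B_1\subset\tilde S\subset B_\nu$. Let $\tilde\psi$ be $\psi_\varepsilon/(\varepsilon b)$ in the new variables, and let $\eta_*$ be the image of $0$. For small $\varepsilon$,
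$$-2\le\tilde\psi\le0\ \text{ on }\tilde S,\qquad\tilde\psi=0\ \text{ on }\partial\tilde S,\qquad\tilde\psi(\eta_*)=-1.$$
It follows that $\partial\tilde\psi(B_{1/2})\subset B_4$, and that $\partial\tilde\psi(\tilde S)$ contains the polar body $\Pi=(\tilde S-\eta_*)^\circ$.

The body $\Pi$ contains $B_{1/(2\nu)}$. It also contains the vector representing the functional $\eta_1/\delta_\varepsilon$. Evaluation at $\bar\eta$ shows that this vector has length at least $b/(2\nu\delta_\varepsilon)$. Hence $|\Pi|\to\infty$.

Subgradients have changed by an affine map, so the transformed weight $\tilde G$ still has a concave $m$-th root. Its domain contains $\operatorname{int}\Pi$, and we extend it by zero. Concavity gives $\tilde G\ge2^{-m}\tilde G(0)$ on $\frac12\Pi$, and $\tilde G\le C(\nu,m)\tilde G(0)$ on $B_4$. Ratios of measures are unchanged by the normalization. Therefore
$$2^{-m-\nu}\tilde G(0)|\Pi|\le\int_{\partial\tilde\psi(\tilde S)}\tilde G\le C'\int_{\partial\tilde\psi(B_{1/2})}\tilde G\le C''\tilde G(0),$$
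with $C',C''$ independent of $\varepsilon$. This contradicts $|\Pi|\to\infty$. ∎

## 5. Centring in the long directions

**Proposition 5.** *Let $1\le k\le N$ and $\kappa>0$. There are $\delta,M>0$, depending only on $n,\alpha,\kappa$, with the following property. If a flow satisfies*
$$a_k(t)\ge\kappa\,d(t)\qquad\text{for all }t\in[0,T), \tag{10}$$
*then $\Omega_0$ has a $\delta$-deep point $q$ with $|q|\le Ma_{k+1}(0)$.*

*Proof.* Let $\pi$ be the orthogonal projection of $\mathbb R^N$ onto $\mathbb R^k=\mathbb R^k\times\{0\}$. Call $L\in GL(N)$ *admissible* if $\pi L=\pi$.

Call a sequence of convex bodies $(W_i)_{i\ge0}$ in $\mathbb R^N$ a *model* if there are flows $\Omega^j$ satisfying (10), with initial diameter $1$, and admissible maps $L_j$, such that
$$L_j^{-1}\to\pi,\qquad L_j\Omega^j_{t_i}\to W_i\quad\text{for each }i .$$
Here $t_i=(1-2^{-i})T_j$ refers to the $j$-th flow. Let $h_i$ be the support function of $W_i$, and let $P_i=\pi W_i$. Interiors, boundaries and normals of $P_i$ are taken in $\mathbb R^k$.

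Note that $\Omega^j_{t_i}\to P_i$. So $d_i:=\operatorname{diam}P_i\to0$ by (8), and $DP_i$ contains the $k$-disc of radius $\kappa d_i$ by (10). The bodies $W_i$ are nested and contain $0$.

**Step 1. If the proposition fails, there is a model with $0\in\partial P_0$.**

Take flows $\Omega^j$ satisfying (10), of initial diameter $1$, such that $\Omega^j_0$ has no $\frac1j$-deep point of norm at most $j\,a_{k+1}(\Omega_0^j)$. Considering the centroid shows that $a_{k+1}(\Omega^j_0)\to0$.

Rotate so that the axes $b_1\ge\dots\ge b_N$ of the John ellipsoid of $D\Omega_0^j$ lie along the coordinate axes, and put
$$L_j=\operatorname{diag}(1,\dots,1,b_{k+1}^{-1},\dots,b_N^{-1}).$$
The bodies $D(L_j\Omega_0^j)$ lie between two fixed balls. By (3) and Blaschke's selection theorem, a subsequence yields a model.

If $0\in\operatorname{int}P_0$, choose $y\in\operatorname{int}W_0$ with $\pi y=0$. For some fixed $\delta>0$ and all large $j$, the point $L_j^{-1}y$ is $\delta$-deep in $\Omega^j_0$. Its norm is at most $|y|\,a_{k+1}(\Omega_0^j)$, contrary to the choice of $\Omega^j$. So $0\in\partial P_0$.

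The remaining steps show that no such model exists.

**Step 2. Two properties of every model.** Let $i\ge1$.

*(P1) On each compact subset of $\{h_0>h_i\}\subset S^n$, the measure $S_{W_i}$ lies between two positive multiples of the uniform measure on $S^{k-1}=S^n\cap\mathbb R^k$.*

*(P2) $W_i=W_0\cap\pi^{-1}(P_i)$.*

To prove (P1), fix $\eta>0$. Let $\chi\ge0$ be continuous, homogeneous of degree $0$, and supported where $h_0-h_i\ge\eta\,w_{W_i}$. Write $\Omega=\Omega^j_{t_i}$ and $w=w_\Omega$. The transformation law for surface area measures gives
$$\frac1{|L_j\Omega|}\int\chi\,w_{L_j\Omega}\,dS_{L_j\Omega}=\frac1{|\Omega|}\int\chi(L_j^{-\top}x)\,wF^{p-1}\,dx. \tag{11}$$

For large $j$, wherever the right integrand is nonzero we have $u(x,0)-u(x,t_i)\ge\eta w/2$. There (4) gives
$$\tfrac12\beta\eta\,w\le T_jF\le2^{i+1}w .$$
By (6) and (3), $|\Omega|$ is comparable to $T_j^{1-p}$. So (11) is comparable to $\int\chi(L_j^{-\top}x)\,w^p\,dx$, with constants depending only on $n,\alpha,i,\eta$.

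The functions $w^p$ are uniformly integrable, because $d|x\cdot\xi|\le w\le d$ and $p>-1$. Hence the last integral converges to
$$\int_{S^n}\chi(\pi x)\,w_{P_i}(\pi x)^p\,dx=c(n,k,p)\int_{S^{k-1}}\chi\,w_{P_i}^p .$$
Weak continuity of surface area measures now gives (P1).

For (P2), let $W'=W_0\cap\pi^{-1}(P_i)\supset W_i$. Its support function equals $h_i$ on $S^{k-1}\cup\{h_0=h_i\}$. By (P1), this set has full $S_{W_i}$-measure. Minkowski's inequality gives
$$|W_i|=\frac1N\int h_{W'}\,dS_{W_i}\ge|W_i|^{n/N}|W'|^{1/N},$$
so $W'=W_i$.

**Step 3. A blow-up makes the fibres monotone.**

Let $\mathcal C=\bigcup_{s>0}s\operatorname{int}P_0$. We show that a model with $0\in\partial P_0$ can be chosen to have the following additional property.

*(P3) For each unit $e\in\mathcal C$ there is $v\in\mathbb R^N$ with $\pi v=e$ such that, for all $i$,*
$$y\in W_i,\quad r\ge0,\quad\pi y+re\in P_i\quad\Longrightarrow\quad y+rv\in W_i .$$

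Start with any model $(W_i)$ with $0\in\partial P_0$. Let $E_l$ be the John ellipsoid of $d_l^{-1}DW_l$. Its projection $\pi E_l$ lies between two fixed $k$-discs. Let $\phi_l$ be the $E_l$-orthogonal projection onto $\ker\pi$, followed by a linear map of $\ker\pi$ taking $E_l\cap\ker\pi$ to the unit ball. Then $A_l=\pi+\phi_l$ is admissible, and $A_lE_l$ lies between two fixed balls.

Put $\Phi_l=d_l^{-1}A_l$. Each sequence $(\Phi_lW_{l+i})_{i\ge0}$ is a model: restart the flows at $t_l$, rescale them, and use the maps $A_lL_j$. Along a subsequence, $\Phi_lW_{l+i}\to W_i'$ for all $i$. The limits have interior by (3), and they form a model by a diagonal argument. All $P_l$ lie in one half-space of $\mathbb R^k$ with $0$ on its boundary, so $0\in\partial P_0'$.

We verify (P3) for $(W_i')$. Suppose $se\in\operatorname{int}P_0'$ with $s>0$. Then $sd_le\in P_l$ for large $l$. In particular there is $y_*\in W_0$ with $\pi y_*=s_0e$ for some $s_0>0$. Put $v_l=A_ly_*/s_0$, so that $\pi v_l=e$. By (P2), $(sd_l/s_0)y_*\in W_l$ for large $l$; that is, $sv_l\in\Phi_lW_l$. So the $v_l$ are bounded, and we may assume $v_l\to v$.

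Let $y\in W_i'$ and $r\ge0$, with $\pi y+re\in\operatorname{int}P_i'$. Choose $y_l\in\Phi_lW_{l+i}$ with $y_l\to y$, and put $\vartheta_l=rd_l/s_0\to0$. Then
$$(1-\vartheta_l)y_l+rv_l=(1-\vartheta_l)y_l+\vartheta_l\Phi_ly_*\in\Phi_lW_0 .$$
For large $l$ the projection of this point lies in $d_l^{-1}P_{l+i}$. By (P2) the point lies in $\Phi_lW_{l+i}$. Hence $y+rv\in W_i'$.

If only $\pi y+re\in P_i'$, apply this to $(1-\vartheta)y+\vartheta y_0$ and $(1-\vartheta)r$, where $y_0\in\operatorname{int}W_i'$, and let $\vartheta\to0$. This proves (P3). We now drop the primes.

**Step 4. A cap that can be reflected.**

There is a unit vector $e\in\mathcal C$ with $z\cdot e\ge0$ for all $z\in P_0$. (This fact is also used in [GN, Lemma 2.4].) Otherwise the open cone $\mathcal C$, which does not contain $0$, is disjoint from its dual cone $\mathcal C^*$. Some $\xi\ne0$ is then nonnegative on $\mathcal C$ and nonpositive on $\mathcal C^*$. This gives $\xi\in\mathcal C^*$ and $|\xi|^2\le0$, which is absurd.

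Choose $s,r>0$ such that $P_0$ contains the $k$-disc of radius $4r$ about $se$. Fix $i\ge1$ with $P:=P_i\subset B_r$. Every unit $e'\in\mathbb R^k$ with $|e'-e|\le r/s$ then lies in $\mathcal C$ and satisfies
$$h_0(\xi)-h_i(\xi)\ge2r\qquad\text{for }\xi\in S^{k-1}\text{ with }\xi\cdot e'\ge0. \tag{12}$$

Let $\Gamma$ be the compact set of points of $\partial P$ that have an outer unit normal $\xi$ with $\xi\cdot e\ge0$. We claim that $z\cdot e>0$ on $\Gamma$.

Suppose $z\in\Gamma$ and $z\cdot e=0$. Then $z$ has the two distinct normals $\xi$ and $-e$. They are not opposite, since $P$ has interior. So $k\ge2$, and $h_P$ is linear on the two-dimensional cone they span. Choose $e'$ as above with $\xi\cdot e'>0$. Then the convex function
$$\psi(\eta)=h_P(\eta+e'),\qquad\eta\in\mathbb R^k\cap e'^\perp,$$
is affine on a segment. We show that this contradicts Lemma 4.

Let $Q$ be the projection of $P$ along $e'$. The set $\partial\psi(\eta)$ is the projection of the face of $P$ with normal $\eta+e'$. So the range of $\partial\psi$ lies between $\operatorname{int}Q$ and $Q$.

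For $z'\in P$, let $g(z')$ be the $(N-k)$-dimensional volume of the fibre $W_i\cap\pi^{-1}(z')$; if $k=N$, put $g=1$. With $m=\max(N-k,1)$, the function $g^{1/m}$ is concave by the Brunn–Minkowski inequality. By (P3), $g$ is nondecreasing in the direction $e'$.

For $\zeta\in Q$, let $G(\zeta)$ be the value of $g$ at the top end of the chord of $P$ over $\zeta$. This is the maximum of $g$ on that chord. So $G^{1/m}$ is concave, and $G>0$ on $\operatorname{int}Q$.

Let $E\subset\mathbb R^k\cap e'^\perp$ be a Borel set, and let $E'\subset S^{k-1}$ be the set of directions of $E+e'$. The part of $\partial W_i$ with normals in $E'$ is the union of the fibres over the part of $\partial P$ with normals in $E'$. Computing the volume of its projection along $e'$ in two ways gives
$$\int_{E'}\xi'\cdot e'\,dS_{W_i}(\xi')=\int_{\partial\psi(E)}G .$$
By (P1) and (12), the left side is comparable to $|E|$ for $E$ in any fixed ball. So Lemma 4 applies and $\psi$ is strictly convex. This contradiction proves the claim.

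Choose $\lambda>0$ with $z\cdot e\ge2\lambda$ on $\Gamma$. The top end of every chord of $P$ parallel to $e$ lies in $\Gamma$, as one sees by separating $\operatorname{int}P$ from the ray above that end. So $z\in P$ and $z\cdot e\le\lambda$ imply $z+2(\lambda-z\cdot e)e\in P$. With $v$ given by (P3), we obtain
$$y\in W_i,\quad y\cdot e\le\lambda\quad\Longrightarrow\quad\widehat{\mathcal R}y:=y+2(\lambda-y\cdot e)v\in W_i. \tag{13}$$

**Step 5. Return to the flows.**

Let $\Omega^j$ and $L_j$ define the present model. Put $e_j=L_j^{-1}v/|L_j^{-1}v|$. Since $L_j^{-1}\to\pi$, we have $L_j^{-1}v\to e$. Let $\mathcal R_j$ be the Euclidean reflection in $\{y\cdot e_j=\lambda\}$. Then, locally uniformly in $y$, we have $L_j^{-1}y\cdot e_j\to y\cdot e$ and
$$L_j\mathcal R_jL_j^{-1}y=y+2\big(\lambda-L_j^{-1}y\cdot e_j\big)\frac{v}{|L_j^{-1}v|}\longrightarrow\widehat{\mathcal R}y .$$

By (13), the set $L_j\mathcal R_j(\Omega^j_{t_i}\cap\{y\cdot e_j\le\lambda\})$ lies within distance $o(1)$ of $L_j\Omega^j_{t_i}$. The bodies $D(L_j\Omega^j_{t_i})$ contain a fixed ball. Therefore
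$$\mathcal R_j\big(\Omega^j_{t_i}\cap\{y\cdot e_j\le\lambda\}\big)\subset\Omega^j_{t_i}+\varepsilon_jD\Omega^j_{t_i}\qquad\text{with }\varepsilon_j\to0 .$$
Lemma 3 gives $\lambda\le C\varepsilon_j^\beta\to0$, a contradiction. ∎

## 6. Proof of Theorem B

**Proposition 6.** *For $1\le k\le N+1$ there are $\delta_k\in(0,1)$ and $M_k\ge1$, depending only on $n,\alpha$, such that the initial body of every flow has a $\delta_k$-deep point of norm at most $M_ka_k(0)$.*

*Proof.* For $k=1$, take the centroid. Assume the statement for some $k\le N$.

*The $k$-th axis persists.* Every $\Omega_s$ has a $\delta_k$-deep point $q_s$ with $|q_s|\le M_ka_k(0)$. Apply Lemma 2 with $\rho=2M_ka_k(0)$ and $\varepsilon=\frac12$. We obtain $\Lambda=\Lambda(n,\alpha)$ such that $\frac12Y+\frac12\bar q\subset\Omega_t$ whenever $d(t)\ge\Lambda a_k(0)$.

The set $Y$ contains a $k$-disc of radius $\delta_ka_k(0)$ about $q_0$. The point $\frac12(q_0+\bar q)$ is $\frac{\delta_k}2$-deep in $\Omega_0$. Thus, if $d(t)\ge\Lambda a_k(0)$, then
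$$a_k(t)\ge\delta_ka_k(0),\quad\text{and }\Omega_t\text{ contains a point that is }\tfrac{\delta_k}2\text{-deep in }\Omega_0. \tag{14}$$

Let $t_*\ge0$ be the first time with $d(t_*)\le\Lambda a_k(0)$. Then (14) holds at $t_*$, trivially so if $t_*=0$. In particular, $\varphi=d/a_k$ satisfies $\varphi(t_*)\le\Lambda/\delta_k$.

*After $t_*$ the first $k$ axes remain comparable.* Suppose $\varphi(t)>\Lambda/\delta_k$ for some $t>t_*$. Let $t'<t$ be the last earlier time with $\varphi(t')=\Lambda/\delta_k$. Let $t''>t'$ satisfy $d(t'')=\Lambda a_k(t')$.

By (14) for the flow restarted at $t'$, we have $a_k(t'')\ge\delta_ka_k(t')$. Hence $\varphi(t'')\le\Lambda/\delta_k$, which forces $t''>t$. So $a_k(t)\ge\delta_ka_k(t')$, and $\varphi(t)\le\Lambda/\delta_k^2$. Thus the flow restarted at $t_*$ satisfies (10) with $\kappa=\delta_k^2/\Lambda$.

*Conclusion.* By Proposition 5, $\Omega_{t_*}$ has a $\delta$-deep point $q$ with $|q|\le Ma_{k+1}(t_*)\le Ma_{k+1}(0)$. By (14), some $y\in\Omega_{t_*}$ is $\frac{\delta_k}2$-deep in $\Omega_0$. The point $y'=q+\delta(q-y)$ lies in $\Omega_{t_*}\subset\Omega_0$. Hence
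$$q=\frac{y'+\delta y}{1+\delta}$$
is $\frac{\delta\delta_k}{2(1+\delta)}$-deep in $\Omega_0$. This completes the induction. ∎

Since $a_{N+1}=0$, the case $k=N+1$ says that the origin is uniformly deep in every $\Omega_t$. This is Theorem B(a).

Lemma 2 now applies with $q_s=0$ and any $\rho>0$, which gives the first inclusion in (b). Take $\rho=c_0d(t)$, with $c_0\le1$ so small that the factor is at least $\frac12$. Since $\Omega_0\cap B_{c_0d}\supset c_0(\Omega_0\cap B_d)$, the rest of (b) follows.

Part (c) is (6) for the flow restarted at $t$. ∎

## 7. Proof of Theorem A

Put $s=\log(r_0/R)$, $\tilde u=u/R$, $A=\nabla^2\tilde u+\tilde uI$ and $\tilde F=(\det A)^{-\alpha}$. Then
$$\partial_s\tilde u=\tilde u-\tilde F. \tag{15}$$
The times $s_0,s_1,s_2$ below depend only on $n$ and $\alpha$.

**Bounds for $\tilde u$.** Comparison with balls gives $\min u\le R\le\max u\le d$. Theorem B(a) gives $B_{cr_0}\subset\Omega_0$, and then Theorem B(b) gives
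$$\min u(\cdot,t)\ge c_1\min(r_0,d(t)). \tag{16}$$
If $R<c_1r_0$, the minimum on the right must be $d(t)$. Hence
$$c_1\le\tilde u\le c_1^{-1}\qquad\text{for }s\ge s_0. \tag{17}$$

**Higher derivatives.** We follow [GN, Section 5], in a form that does not involve the initial data. For large $s$ we have $t\ge T/2$, since $R(0)\ge r_0$. So (4) and (17) give $\tilde F\le C$.

Next, restart at the time $t'$ with $R(t')=2c_1^{-2}R(t)$. For large $s$, (17) gives $u(t')-u(t)\ge R(t)/c_1$. The second inequality in (4) then gives $\tilde F\ge c$. If $n=1$, this already bounds $A$ above and below.

If $n\ge2$, let $\sigma=\operatorname{tr}A$. We use the convexity of $A\mapsto(\det A)^{-\alpha}$ and the identity $\Delta A_{ij}=\nabla_i\nabla_j\sigma+nA_{ij}-\sigma\delta_{ij}$. They give
$$\partial_s\sigma\le\alpha\tilde F(A^{-1})^{ij}\nabla_i\nabla_j\sigma+\sigma+n(n\alpha-1)\tilde F-\alpha\tilde F\sigma\operatorname{tr}A^{-1}.$$
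Since $\operatorname{tr}A^{-1}\ge c(\sigma/\det A)^{1/(n-1)}$, the maximum of $\sigma$ satisfies $\sigma_{\max}'\le C-c\,\sigma_{\max}^{n/(n-1)}$. After one unit of time it is bounded independently of its starting value. Thus $cI\le A\le CI$.

Equation (15) is now uniformly parabolic and concave. The Krylov and Schauder estimates [K] give
$$\|\tilde u(\cdot,s)\|_{C^\ell}\le C_\ell\qquad\text{for all }\ell\text{ and }s\ge s_1. \tag{18}$$

**Uniform convergence.** We claim that $\tilde u(\cdot,s)\to1$ as $s\to\infty$, uniformly over all flows. Otherwise, time translates of a sequence of flows converge to a solution $U\not\equiv1$ of (15) on $S^n\times\mathbb R$. It satisfies the bounds above, and $\min U\le1\le\max U$ at every time.

The scale-invariant quantity $J(U(s))$ is bounded and nonincreasing. Any subsequential limit of translates of $U$ as $s\to\pm\infty$ therefore has constant $J$. By the equality case of (5), it consists of balls centred at $0$. All such balls have the same value of $J$, so $J$ is constant along $U$ itself. Thus each $U(\cdot,s)$ is a constant, which must be $1$. This contradiction proves the claim.

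**The rate.** Put $v=\tilde u-1$ and $\mu=(n+2)\alpha-1$, and let $\|\cdot\|$ be the $L^2$ norm. By (15), (18) and interpolation,
$$\partial_sv=(\alpha\Delta+n\alpha+1)v+\mathcal Q,\qquad\|\mathcal Q\|\le C\|v\|_{C^2}^2\le C\|v\|^{3/2}. \tag{19}$$
The linear operator has eigenvalues $n\alpha+1$ and $1$ on spherical harmonics of degrees $0$ and $1$. Its other eigenvalues are at most $-\mu$, with equality in degree $2$.

Let $X$ and $Y$ be the squared norms of the parts of $v$ of degree $\le1$ and of degree $\ge2$. Then
$$X'\ge2X-C(X+Y)^{5/4},\qquad Y'\le-2\mu Y+C(X+Y)^{5/4}.$$
By uniform convergence, we can choose $s_2$ so that $X+Y$ is as small as we wish for $s\ge s_2$. Then $X-Y$ is nondecreasing and tends to $0$, so $X\le Y$. It follows that
$$Y'\le(-2\mu+CY^{1/4})Y\le-\mu Y .$$
Hence $\int_{s_2}^\infty Y^{1/4}\,ds\le C$, and the first of these two inequalities gives
$$\|v(s)\|\le Ce^{-\mu(s-s_2)}\|v(s_2)\|\qquad(s\ge s_2). \tag{20}$$

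Finally, $v$ is the difference of two solutions of (15). So it solves a homogeneous linear uniformly parabolic equation whose coefficients are bounded in every $C^\ell$. Interior estimates give $\|v(s)\|_{C^\ell}\le C_\ell e^{-\mu s}$ for $s\ge s_2+1$. This is Theorem A, with $\theta=e^{-s_2-1}$. ∎

## 8. Sharpness

**Proposition 7.**

*(i) For $\alpha>1/2$, the exponent $(n+2)\alpha-1$ in Theorem A cannot be increased.*

*(ii) Let $0<\alpha\le1/2$, and let $\Omega_0$ be the ellipsoid with semi-axes $L,1,\dots,1$, so that $r_0=1$. As $L\to\infty$, we have $T\to\infty$, and $d(T-\tau)\to\infty$ for every fixed $\tau>0$. So Theorem A fails for these $\alpha$, with any exponent.*

*Proof.* (i) Take $u(\cdot,0)=1+\varepsilon\phi$, where $\phi\neq0$ is a spherical harmonic of degree $2$. By symmetry the extinction point is $0$. By comparison with balls, $T=\beta+O(\varepsilon)$, and also $r_0=1+O(\varepsilon)$.

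Smooth dependence on the initial data gives $\|v(s_2)\|=O(\varepsilon)$ and $\int v(s_2)\phi\ge c\varepsilon$ for small $\varepsilon>0$. By (19) and (20),
$$\frac d{ds}\Big(e^{\mu s}\int v\phi\Big)=O\big(\varepsilon^{3/2}e^{-\mu s/2}\big)\qquad(s\ge s_2).$$
So for small $\varepsilon$, the quantity $e^{\mu s}\int v\phi$ has a positive limit.

(ii) The area of $\partial\Omega_t$ is at most $CL$. By Hölder's inequality,
$$-\frac d{dt}|\Omega_t|=\int_{S^n}K^{\alpha-1}\le CL^{1-\alpha}.$$
Hence $T\ge cL^\alpha\to\infty$.

Suppose $d(T-\tau)$ stays bounded along a sequence $L\to\infty$. In the rest of the proof, constants may depend on this bound and on $\tau$. By (3), restarted at $T/2$, we have $d(T/2)\le CT$. Since $\Omega_{T/2}\subset\mathbb R\times B^n_1$, this gives $u(x,T/2)\le CT|x_1|+1$. By (4),
$$F(x,T/2)\le C(|x_1|+1/T).$$
Cauchy's formula for the projection of $\Omega_{T/2}$ along the first axis now yields
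$$2|B_1^n|\ge\int_{S^n}|x_1|F^{-1/\alpha}\,dx\ge c\int_{S^n}\frac{|x_1|}{(|x_1|+1/T)^{1/\alpha}}\,dx .$$
Since $1/\alpha\ge2$, the right side tends to infinity. This is a contradiction. ∎

## 9. Proof of Theorem C

Theorem B(a) gives $-c\,\mathcal O\subset\mathcal O$. So the recession cone of the open convex set $\mathcal O$ is a linear subspace, say $\mathbb R^k$. Then $\mathcal O=\mathbb R^k\times\mathcal D$, where the convex set $\mathcal D$ contains no ray and is therefore bounded. Since $d(t)\ge R(t)\to\infty$ as $t\to-\infty$, we have $k\ge1$.

If $k=n+1$, the inradius of $\Omega_{t'}$ tends to infinity as $t'\to-\infty$. Fix $t$, apply Theorem A with initial time $t'$, and let $t'\to-\infty$. We obtain $u(\cdot,t)\equiv R(t)$.

For the converse, fix $1\le k\le n$ and $\mathcal D$, and run the flow from $B_L^k\times\overline{\mathcal D}$ with $L$ large. By symmetry its extinction point $z_L$ lies in $\{0\}\times\overline{\mathcal D}$. By Theorem B(c) its lifetime tends to infinity with $L$. Shift time so that extinction occurs at time $0$.

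Fix $t<0$. If $d(t)\ge2\operatorname{diam}\mathcal D$, Theorem B(b) gives $|\Omega_t|\ge c|\mathcal D|\,d(t)^k$. Theorem B(c) then gives
$$d(t)^{1+(k-1)\alpha}\le C|t|\,|\mathcal D|^{-\alpha}.$$
So $d(t)$ is bounded independently of $L$. By (16), the inradius of $\Omega_t$ is bounded below independently of $L$.

Choose a sequence $L\to\infty$ along which $z_L\to z$ and the bodies at times $-1,-2,\dots$ converge. By continuous dependence, the limits belong to a compact ancient solution. It lies in $\mathbb R^k\times\overline{\mathcal D}$ and shrinks to $z$ at time $0$.

Fix $\rho>0$. By Theorem B(b) and $d\ge R$, for all sufficiently negative $t$ the body at time $t$ contains
$$z+\big(1-C(\rho/R(t))^\gamma\big)\Big(\big((\mathbb R^k\times\mathcal D)-z\big)\cap B_\rho\Big).$$
Letting $t\to-\infty$ and then $\rho\to\infty$ shows that $\mathcal O=\mathbb R^k\times\mathcal D$. ∎
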